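\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\iprods}[1]{\langle #1\rangle}
\newcommand{\norms}[1]{\Vert #1\Vert}
\newcommand{\Ot}{\widetilde{O}}

\title{A Primal-Dual-Primal Framework for Incremental Topological Ordering and Difference Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

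\begin{document}
\maketitle

\begin{abstract}
A directed graph on $n$ vertices receives $m\geq n$ arcs, one at a time. After each arc, we must be able to say which of two given vertices comes first in a topological order of the strongly connected components. For every fixed $\varepsilon>0$, we solve this problem deterministically with total update time $O(m^{1+\varepsilon})$ and \textit{constant} worst-case query time. The best earlier bounds known to us are $\Ot(m^{4/3})$, which is randomized, and $O(n^2\log n)$. Our bounds hold more generally for maintaining an exact solution of a growing system of difference constraints with polynomially bounded integer data. The method resembles the primal-dual-primal scheme of Tran-Dinh, Liang, and Toh. We iterate on a dual flow problem and recover vertex labels by dualizing the direction-finding subproblem. The main new tool is a fully dynamic data structure that evaluates any coordinate of an approximate solution of this dualized subproblem in constant time.

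\vspace{1ex}
\noindent\textbf{Keywords:} Topological ordering; incremental algorithm; difference constraints; primal-dual-primal framework; variable-metric method; Lipschitz extension.

\vspace{1ex}
\noindent\textbf{AMS subject classifications:} 68W40, 05C85, 90C35, 90C51.
\end{abstract}

\section{Introduction}\label{sec:intro}

\paragraph{Problem statement.}
Let $V$ be a set of $n$ vertices. Arcs $e=(u,v)$ with integer weights $c_e$ arrive one by one, and $E$ denotes the set of arcs received so far. We want to maintain a solution $p\in\R^V$ of
\begin{equation}\label{eq:system}
c_e+p_v-p_u\geq 0\qquad\text{for all } e=(u,v)\in E,
\end{equation}
in which the inequality is strict for every arc that does not lie on a cycle of weight zero. A query names a vertex $v$ and receives $p_v$. All queries between two consecutive insertions refer to the same vector $p$. If \eqref{eq:system} becomes infeasible, we must report this at once.

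The central case is $c=0$. Then $p$ is constant on each strongly connected component and increases strictly along every arc between components. This is the \textit{incremental topological ordering} problem.

\paragraph{Motivation.}
For three decades, algorithms that detect the first cycle in a growing graph generally did so by maintaining a topological order. Chen, Kyng, Liu, Meierhans, and Probst Gutenberg \cite{CKLMP} separated the two tasks. Their interior-point method detects cycles and maintains strongly connected components in total time $m^{1+o(1)}$, but it produces no order. They point out in \cite[Section 1.2]{CKLMP} that they do not know how to obtain one with their techniques. This leaves the following question.
\begin{itemize}
\item \textit{Can a topological order be maintained under $m$ insertions in total time close to linear?}
\end{itemize}
The difficulty is that an order is a vector on the vertices, whereas the method of \cite{CKLMP} stores a flow on the arcs. When the flow can no longer be improved, duality shows that suitable vertex labels exist. The flow even determines the label difference across each arc up to a small relative error. However, if we add these differences along a spanning tree, then the error on a long tree path can reverse a short arc. Recomputing the labels takes at least linear time per insertion. We therefore also ask:
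\begin{itemize}
\item \textit{Given changing approximate differences on the edges of a graph, can we quickly evaluate one vertex function that is consistent with all of them?}
\end{itemize}
We answer both questions affirmatively.

\paragraph{Examples.}
Problem \eqref{eq:system} includes the following tasks.
\begin{enumerate}
\item \textit{Dependency graphs:} With $c=0$, the labels give a valid evaluation order for a circuit or a set of jobs while dependencies are being added \cite{Alpern}.
\item \textit{Temporal networks:} If $p_v$ is the time of event $v$, then \eqref{eq:system} expresses minimum and maximum delays \cite{Dechter}, and a solution is a schedule.
\item \textit{Shortest-path potentials:} A solution turns the arc weights into nonnegative reduced weights, so Dijkstra's algorithm can be run at any moment.
\item \textit{Two-satisfiability:} An order of the components of the implication graph determines a satisfying assignment \cite{APT}.
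\end{enumerate}

\paragraph{Literature review.}
The study of incremental topological ordering goes back at least to \cite{Alpern}. The total time $O(mn)$ of \cite{MNR} was reduced to $O(m^{3/2})$ in \cite{HKMST}, and to $O(m\min\{m^{1/2},n^{2/3}\})$ and $O(n^2\log n)$ in \cite{BFGT}. With randomization, Bernstein and Chechik \cite{BC} obtained $\Ot(m\sqrt{n})$, and Bhattacharya and Kulkarni \cite{BK} obtained $\Ot(m^{4/3})$. The last bound was extended to strongly connected components in \cite{BDP}. For general weights, the classical method of \cite{RSJM} repairs a solution of \eqref{eq:system} in time $O(m+n\log n)$ per insertion.

A second line of work starts from the minimum-cost flow algorithm of \cite{CKLPPS} and its incremental use in \cite{BLS}. It includes the results of \cite{CKLMP}, a simpler solver \cite{KMPS}, and approximate incremental single-source distances \cite{Liu}. These methods can decide when \eqref{eq:system} becomes infeasible, but to our knowledge none of them maintains a solution. The method of \cite{Decr} does iterate on vertex potentials. It is designed for arc deletions, under which a feasible potential remains feasible.

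\paragraph{Our approach.}
Our plan resembles that in the work of Tran-Dinh, Liang, and Toh \cite{TLT} on composite convex minimization. They fit a linear term to the starting point and follow a homotopy with a variable-metric method. In their primal-dual-primal scheme, this method runs on the Fenchel dual, and each subproblem is dualized once more. An inexact solution of the dualized subproblem then serves as the primal output.

Here, the continuation runs over the sequence of arcs, and the linear term is adjusted so that an insertion preserves dual feasibility. Where \cite{TLT} uses a Hessian norm, we use a weighted $\ell_1$-norm. The dual iteration is a variant of the methods in \cite{BLS,CKLMP,CKLPPS}. The dualized subproblem becomes a Lipschitz extension problem, and we can afford to solve it with a loss of a small power of $m$.

Our solver for this subproblem builds on several known ideas. Sparse covers come from \cite{AP}, and their maintenance under deletions by ball growing from \cite{BGS,Chuzhoy}. Passing from deletions to general updates through a smaller graph on terminals and clusters follows \cite{CZ,FGNS}. Distances to cluster boundaries are used for static $\ell_1$-oblivious routing in \cite{RGHZL}. The dynamic version in \cite{CKLMP} does not maintain the corresponding weights. Our extension formula is modeled on that of McShane \cite{McShane}.

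\paragraph{Our contribution.}
We prove the following results, all with deterministic algorithms.
\begin{itemize}
\item[(a)] We maintain a vertex function that matches prescribed edge differences, within a small polynomial multiple of their tolerances, under edge insertions and deletions. Each value is available in constant time (Theorem~\ref{th:oracle}).
\item[(b)] We maintain a solution of \eqref{eq:system}, for polynomially bounded weights, in total time $O(m^{1+\varepsilon})$ with constant query time (Theorem~\ref{th:main}).
\item[(c)] We obtain the same bounds for a topological order of an acyclic graph, or of the strongly connected components of any graph (Corollary~\ref{co:order}).
\end{itemize}
Two comments on the scope of (c) are needed. First, it lowers the exponent $4/3$ to $1+\varepsilon$ while keeping constant-time order queries, and later arcs may depend on earlier answers. Second, labels are computed on demand. We do not keep the vertices in a linked list, and we do not bound the number of vertices whose position changes. Whether an explicit list can be maintained equally fast remains open.

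\paragraph{Paper organization.}
Section~\ref{sec:prelim} fixes notation and states the three known results that we use. Section~\ref{sec:framework} derives the algorithm. Section~\ref{sec:oracle} develops the data structure for the dualized subproblem. Section~\ref{sec:analysis} establishes correctness and complexity, and Section~\ref{sec:app} treats topological ordering. The longer proofs are in the appendices.

\section{Preliminaries: Compatible potentials and graph subroutines}\label{sec:prelim}

\subsection{Basic notation and concepts}
Graphs may have parallel edges but no loops. A cycle in $E$ is directed and simple. For an arc or oriented edge $e=(u,v)$, we write $(Dy)_e:=y_v-y_u$. A \textit{circulation} is a vector $\Delta$, of arbitrary signs, with $D^{\top}\Delta=0$. For a positive vector $\ell$, we use the pair of dual norms
\[
\norms{\Delta}_{\ell}:=\sum_e\ell_e|\Delta_e|\qquad\text{and}\qquad\norms{g}_{\ell}^{*}:=\max_e|g_e|/\ell_e .
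\]
Arithmetic operations have unit cost. Hidden constants and $o(1)$ terms may depend on $\varepsilon$, on the integer $r$ below, and on the exponents in polynomial bounds. The notation $\Ot$ also hides polylogarithmic factors.

\subsection{Three known subroutines}
The first result follows from the deterministic minimum-cost flow algorithm of \cite{Det} and the shortest-path reduction in \cite{CKLPPS}.

\begin{fact}[\cite{Det,CKLPPS}]\label{fa:static}
Consider a directed graph with $k$ arcs, $O(k)$ vertices, integer weights in $[-H,H]$, and no negative cycle. Single-source distances can be computed deterministically in time $k^{1+o(1)}\log^{O(1)}(2H)$.
\end{fact}

\begin{fact}[\cite{KMP}]\label{fa:dist}
Let an initially empty undirected graph on at most $N$ vertices undergo at most $N$ edge insertions and deletions, with integer lengths in $[1,N^{O(1)}]$. There are an integer $\alpha=N^{o(1)}$ and a deterministic data structure with total update time $N^{1+o(1)}$ that, given $u$ and $v$, returns a number between $\dist(u,v)$ and $\alpha\cdot\dist(u,v)$ in time $N^{o(1)}$.
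\end{fact}

No degree bound is needed here, since a vertex can be replaced by a path of very short edges. The third result is the min-ratio cycle solver of \cite{CKLMP}, with quality $10\zeta$, step size $10\zeta^2$, and accuracy $\zeta$.

\begin{fact}[{\cite[Section 3]{CKLMP}}]\label{fa:cycle}
There is $\kappa=N^{-o(1)}\leq1$ such that the following holds for every $\zeta\in[N^{-O(1)},1]$. A deterministic data structure maintains a circulation on a graph under arc insertions, where new arcs carry zero flow. Each arc has a length $\ell_e\in[N^{-O(1)},N^{O(1)}]$ and a gradient $g_e$ with $|g_e|\leq N^{O(1)}$. A call to \textsc{Step} has one of two outcomes.
\begin{itemize}
\item[$\mathrm{(i)}$] It adds a circulation $\Delta$ with $\iprods{g,\Delta}=-10\zeta^2$ and $\norms{\Delta}_{\ell}\leq\zeta$. It then reports some arcs with their flows, and the caller may reset $\ell_e$ and $g_e$ on these arcs. The flow on any other arc $e$ is within $\zeta/\ell_e$ of its value when $e$ was last reported or inserted.
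\item[$\mathrm{(ii)}$] It certifies that $|\iprods{g,\Delta}|\leq(10\zeta/\kappa)\norms{\Delta}_{\ell}$ for every circulation $\Delta$.
\end{itemize}
If the numbers of vertices, arcs, and calls are at most $N$, then the total time and the total number of reported arcs are at most $N^{1+o(1)}$.
\end{fact}

\subsection{Compatible potentials}
\begin{definition}\label{de:network}
A \emph{network} is a graph in which each edge has an orientation, an integer length $w_e\geq1$, and an integer increment $b_e$. A vertex function $y$ is \emph{$K$-compatible} with the network if
\[
|(Dy)_e-b_e|\leq Kw_e\qquad\text{for every edge } e.
\]
The network is \emph{balanced} if it has a $1$-compatible function. It is \emph{$H$-bounded} if $w_e\leq H$ and $|b_e|\leq H$ for all $e$.
\end{definition}

Distances in a network use the lengths $w$ and ignore orientations.

\begin{lemma}\label{le:static}
A balanced $H$-bounded network with $k$ edges has a $1$-compatible integer function with values in $[-kH,0]$ that vanishes on isolated vertices. It can be computed in time $k^{1+o(1)}\log^{O(1)}(2H)$.
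\end{lemma}

\begin{proof}
Replace each edge $e=(u,v)$ by an arc $(u,v)$ of weight $w_e+b_e$ and an arc $(v,u)$ of weight $w_e-b_e$. A function $y$ is $1$-compatible exactly when its increase along each arc is at most the weight of that arc. In particular, there is no negative cycle. Join a new source to all non-isolated vertices by arcs of weight zero, and take the distances from it using Fact~\ref{fa:static}. They are $1$-compatible and nonpositive. A simple path uses each edge at most once, and each arc has weight at least $-H$.
\end{proof}

\subsection{Fundamental assumption and feasibility condition}
\begin{assumption}\label{as:A1}
The weights satisfy $|c_e|\leq W$ for a given integer $1\leq W\leq n^{O(1)}$. An upper bound $m\geq n$ on the number of insertions is given, and $m$ exceeds a sufficiently large constant.
\end{assumption}

Subsection~\ref{subsec:remarks} removes the need to know $m$. System \eqref{eq:system} is feasible if and only if $E$ has no cycle of negative weight. We call an arc \textit{tight} if it lies on a cycle of weight zero. Summing \eqref{eq:system} around such a cycle shows that every solution satisfies the constraints of tight arcs with equality. A solution is \textit{strict} if all other constraints hold strictly.

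\section{A Conceptual Primal-Dual-Primal Framework}\label{sec:framework}

\subsection{Parametrization of the feasibility condition}
Define
\begin{equation}\label{eq:barrier}
\delta:=\frac{1}{mW},\qquad\sigma:=m^{-5},\qquad\varphi(x):=-\ln x+\frac{\delta}{x}\quad(x>0).
\end{equation}
The conjugate $\varphi^{*}(-s)$ is finite exactly when $s>0$. We associate with \eqref{eq:system} the composite problem
\begin{equation}\label{eq:primal}
\min_{y\in\R^V}\Big\{\iprods{\xi,y}+\sum_{e\in E}\varphi^{*}\big(-c_e-\sigma-(Dy)_e\big)\Big\},\qquad\text{where }\xi:=\delta D^{\top}\one.
\end{equation}
Its domain consists of the points that satisfy \eqref{eq:system} up to an error smaller than $\sigma$. We only need a well-placed point of this domain, so we are free to choose the linear term. As in \cite{TLT}, we choose it to suit the point from which the iteration starts.

\subsection{The dual problem}
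Up to sign, the Fenchel dual of \eqref{eq:primal} is
\begin{equation}\label{eq:dual}
\min_{x>0}\Big\{\Psi(x):=\sum_{e\in E}\big[(c_e+\sigma)x_e+\varphi(x_e)\big]~\Big|~D^{\top}x=\xi\Big\}.
\end{equation}
The constraint says that $x-\delta\one$ is a circulation. A new arc may make a primal point infeasible, but a dual point stays feasible if we append the coordinate $x_e=\delta$. On the dual side, our choice of $\xi$ is the barrier shift used in \cite{BLS}.

We store $x-\delta\one$ in the data structure of Fact~\ref{fa:cycle}. Let $\bar{x}_e$ be the value of $x_e$ when $e$ was last reported or inserted. The metric and the gradient are
\begin{equation}\label{eq:metric}
\ell_e:=-\varphi'(\bar{x}_e)=\frac{1}{\bar{x}_e}+\frac{\delta}{\bar{x}_e^2}\qquad\text{and}\qquad g_e:=c_e+\sigma-\ell_e.
\end{equation}

\subsection{The dualization of the subproblem}
The search direction approximately solves the problem on the left of
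\begin{equation}\label{eq:subprob}
\max\big\{-\iprods{g,\Delta}~\big|~D^{\top}\Delta=0,\ \norms{\Delta}_{\ell}\leq1\big\}=\min_{y\in\R^V}\norms{Dy+g}_{\ell}^{*}.
\end{equation}
The equality is linear programming duality, and the problem on the right is again in the space of vertex labels. Given an integer $K\geq1$, we set
\begin{equation}\label{eq:params}
\eta:=\frac{1}{8K},\qquad\zeta:=\frac{\kappa\eta}{10},\qquad Q:=16Km^7.
\end{equation}
Outcome (ii) of \textsc{Step} then says that the value of \eqref{eq:subprob} is at most $\eta$. We encode the right-hand problem as a network $\Nc$ with edge set $E$ and
\begin{equation}\label{eq:network}
w_e:=\lceil2\eta Q\ell_e\rceil,\qquad b_e:=\lfloor-Qg_e\rfloor.
\end{equation}
The next lemma shows that a loss of a factor $K$ in this problem is harmless. Its proof is in Appendix~\ref{ap:dualize}.

\begin{lemma}\label{le:dualize}
Suppose that the value of \eqref{eq:subprob} is at most $\eta$ and that $\bar{x}_e\leq2m^7$ for all $e$. Then $\Nc$ is balanced. Moreover, if $\tilde{y}$ is $K$-compatible with $\Nc$, then $y:=\tilde{y}/Q$ satisfies
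\begin{equation}\label{eq:slack}
c_e+\sigma+(Dy)_e\geq\ell_e/2\qquad\text{for all }e\in E.
\end{equation}
\end{lemma}

\subsection{The algorithm}
To remove the error $\sigma$, we treat tight arcs separately. We partition $V$ into \textit{classes}, initially singletons, which will be the connected components formed by the tight arcs. Each vertex stores the representative $\rep(v)$ of its class and an integer offset $o_v$, with $o_{\rep(v)}=0$. To \textit{merge along} an arc $e$ that joins two classes, we give the smaller class the representative of the larger one, and shift its offsets by a constant so that $(Do)_e=-c_e$.

\begin{algorithm}[ht]
\caption{(\textit{A Three-Stage Algorithm for Processing One Arc})}\label{alg:A1}
\begin{algorithmic}[1]
\State \textbf{Stage 1} (\textbf{Warm start}): Insert the arc $e$ with $x_e=\bar{x}_e=\delta$ and the data \eqref{eq:metric}.
\State \textbf{Stage 2} (\textbf{Dual scheme}): Call \textsc{Step} until outcome (ii) occurs. After each outcome (i):
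\State \quad Increase a global counter $t$, which is zero before the first arc.
\State \quad If $t>t_{\max}$, or a reported $x_e$ is outside $[\delta m^{-2},2m^7]$, then \textbf{halt} and declare infeasibility.
\State \quad Otherwise, reset $\ell_e$ and $g_e$ by \eqref{eq:metric} on the reported arcs.
\State \textbf{Stage 3} (\textbf{Return to the primal}): Let $E'$ consist of the new arc and the arcs just reported in Stage 2.
\State \quad Update the edges $E'$ of $\Nc$ by \eqref{eq:network}, as one batch for the data structure of Theorem~\ref{th:oracle}.
\State \quad For each $e\in E'$ with $\ell_e<m^{-2}$, merge along $e$ if it joins two classes.
\State \textbf{Query} $v$: Obtain $\tilde{y}_{\rep(v)}$ from that data structure, and return $p_v:=\tilde{y}_{\rep(v)}/Q+o_v$.
\end{algorithmic}
\end{algorithm}

The values of $K$ and $t_{\max}$ are fixed in Subsection~\ref{subsec:params}.

\section{Solving the dualized subproblem}\label{sec:oracle}
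This section proves the following theorem, which does not depend on the rest of the framework. A change of $w_e$ or $b_e$ counts as a deletion followed by an insertion.

\begin{theorem}\label{th:oracle}
Fix an integer $r\geq2$. Let an initially empty network on at most $M$ vertices undergo nonempty batches of edge insertions and deletions, with at most $M$ insertions in total. Suppose that after every batch it is balanced and $H$-bounded, where $M$ and $H\leq M^{O(1)}$ are given. Then there are an integer $K=M^{3/r+o(1)}$, known in advance, and a deterministic data structure with total update time $M^{1+1/r+o(1)}$ that represents a $K$-compatible integer function after every batch. Any value of this function can be computed with $O(1)$ operations on integers of $O(\log M)$ bits.
\end{theorem}

We may assume that $M$ is large. Let $\alpha=M^{o(1)}$ be the factor in Fact~\ref{fa:dist} for graphs of size at most $M^2$, and put
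\begin{equation}\label{eq:cover_params}
\lambda:=\lceil\log_2M\rceil+3,\quad\omega:=2r^2+1,\quad\mu:=\lceil M^{1/r^2}\rceil,\quad\rho:=4\mu\omega\lambda^2,\quad\Lambda:=4\alpha\rho\lambda.
\end{equation}
Thus $\omega$ is a constant, and $\Lambda=M^{1/r^2+o(1)}\leq M$.

\subsection{Lipschitz covers under deletions}
\begin{definition}\label{de:cover}
Let $G$ be a graph with lengths $w$, and let $R\geq1$ be an integer. An \emph{$R$-cover} is a family of vertex sets, called clusters, each with a depth function $d_C:V(G)\to\{0,\dots,R\}$, such that:
\begin{itemize}
\item[$\mathrm{(C1)}$] $d_C$ vanishes outside $C$, and $|(Dd_C)_e|\leq w_e$ for every edge $e$ of $G$;
\item[$\mathrm{(C2)}$] every vertex $v$ has $d_C(v)=R$ for some cluster $C$;
\item[$\mathrm{(C3)}$] any two vertices of a cluster are at distance less than $\Lambda R$ in $G$;
\item[$\mathrm{(C4)}$] every vertex lies in at most $\omega$ clusters.
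\end{itemize}
\end{definition}

The depth need not equal the current distance to the boundary of the cluster. This freedom matters because deleting an edge cannot violate (C1) or (C2). Depths only have to be changed when a cluster is split.

\begin{lemma}\label{le:cover}
Let $G$ initially have $M'\leq M$ edges and no isolated vertices. An $R$-cover can be maintained explicitly under edge deletions using $M'\lambda^{O(1)}$ operations in total, where an update or query of Fact~\ref{fa:dist} counts as one operation. A cluster never gains a vertex after its creation, and each vertex belongs to at most $\omega\lambda$ clusters over the whole sequence.
\end{lemma}

The proof is given in Appendix~\ref{ap:cover}.

\subsection{Reduction to a smaller network}\label{subsec:reduce}
We divide the updates of a network $\Nc$ into \textit{phases}. At the start of a phase, we compute a $1$-compatible function $h$ with values in $[-MH,0]$ by Lemma~\ref{le:static}. The edges present at that moment are \textit{old}, and edges inserted during the phase are \textit{new}. An endpoint of a new edge is a \textit{terminal} for the rest of the phase.

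Let $G$ be the graph of the surviving old edges. Its vertices are the endpoints of all old edges, surviving or not, and the terminals. Put $R_j:=\Lambda^j$, and let $J\geq1$ be the least integer with $R_J\geq MH$. For $0\leq j<J$, we maintain an $R_j$-cover $\Cc_j$ of $G$ by Lemma~\ref{le:cover}. A terminal that enters $G$ as an isolated vertex receives a singleton cluster of depth $R_j$ in each of these covers. The last family $\Cc_J$ has the single cluster $V(G)$, with constant depth $R_J$. It satisfies (C1) and (C2). Clusters are regarded as distinct objects even if their vertex sets coincide.

The \textit{reduced network} $\Nc'$ has the terminals and the clusters as vertices. It has two kinds of edges:
\begin{itemize}
\item a copy of each surviving new edge $e$, with length $w_e$ and increment $b_e-(Dh)_e$;
\item a \textit{spoke} $(a,C)$, with length $2R_{j+1}$ and increment $0$, whenever a terminal $a$ lies in $C\in\Cc_j$.
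\end{itemize}

\begin{lemma}\label{le:reduce}
If $\Nc$ is balanced and $H$-bounded with at most $M$ edges, then $\Nc'$ is balanced and $2M^3H$-bounded. If $\Nc$ receives $s$ insertions during the phase, then $\Nc'$ receives at most $(2J\omega\lambda+3)s$.
\end{lemma}

\subsection{Solution reconstruction}
Let $z$ be $K'$-compatible with $\Nc'$, where $K'\geq1$, and put $\beta:=4\Lambda^3K'$. A cluster is \textit{active} if it contains a terminal. For $v\in V(G)$, define
\begin{equation}\label{eq:extend}
\hat{z}_v:=\min\Big\{z_C+2K'R_{j+1}+\beta\big(R_j-d_C(v)\big)~\Big|~0\leq j\leq J,\ C\in\Cc_j\text{ active},\ v\in C\Big\}.
\end{equation}
If a terminal exists, then the cluster of $\Cc_J$ is active, so the minimum is well defined. If no terminal exists, or if $v\notin V(G)$, we put $\hat{z}_v:=0$.

Formula \eqref{eq:extend} has at most $J\omega+1$ terms. Each term grows as $v$ approaches the boundary of its cluster. The slope $\beta$ is chosen so that a cluster of a larger scale takes over without a jump.

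\begin{lemma}\label{le:extend}
The function $h+\hat{z}$ is $8\Lambda^3K'$-compatible with $\Nc$.
\end{lemma}

Lemmas~\ref{le:reduce} and~\ref{le:extend} are proved in Appendices~\ref{ap:reduce} and~\ref{ap:extend}. Theorem~\ref{th:oracle} follows by applying the reduction $r$ times, with about $M^{1/r}$ phases at each level. The details are in Appendix~\ref{ap:oracle}.

\section{Correctness and iteration-complexity analysis}\label{sec:analysis}

\subsection{The choice of parameters}\label{subsec:params}
Given $\varepsilon\in(0,1]$, let
\begin{equation}\label{eq:sizes}
r:=\lceil17/\varepsilon\rceil,\qquad N:=\lceil m^{1+13/r}\rceil,\qquad M:=\lceil m^{1+14/r}\rceil\leq m^2.
\end{equation}
We take $\kappa$ from Fact~\ref{fa:cycle} and $K$ from Theorem~\ref{th:oracle}. For large $m$ we have $K\leq M$, so the polynomial bounds on the data \eqref{eq:metric} and \eqref{eq:network} can be fixed before $K$. Finally, we set
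\[
B:=m\big(3+\ln(2m^6W)\big)\qquad\text{and}\qquad t_{\max}:=\frac{B}{5\zeta^2}.
\]
Assumption~\ref{as:A1} gives $B=O(m\log m)$ and $B+1\leq m^2$.

\subsection{Iteration-complexity of the dual scheme}
\begin{theorem}\label{th:dual}
As long as $E$ has no negative cycle, Algorithm~\ref{alg:A1} does not halt, and the following statements hold at all times:
\begin{itemize}
\item[$\mathrm{(a)}$] $t\leq t_{\max}$;
\item[$\mathrm{(b)}$] $\delta m^{-2}\leq x_e\leq2m^7$ for every arc;
\item[$\mathrm{(c)}$] $x_e\leq m^2$ for every arc that is not tight.
\end{itemize}
The algorithm halts while processing the first arc that creates a negative cycle.
\end{theorem}

The proof is in Appendix~\ref{ap:dual}. The bound (a) counts the steps of all insertions together.

\subsection{Primal solution recovery}
Part (c) lets us recognize tight arcs by their large flow. For $c=0$, a criterion of this kind is used in \cite{CKLMP} to find strongly connected components. The following theorem is proved in Appendix~\ref{ap:recover}.

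\begin{theorem}\label{th:recover}
After each execution of Stage 3, an arc is tight if and only if $\ell_e<m^{-2}$. The classes are the connected components formed by the tight arcs, and the vector $p$ returned by the queries is a strict solution of \eqref{eq:system}.
\end{theorem}

\subsection{Overall complexity}
We can now state the main result. Its proof is in Appendix~\ref{ap:main}.

\begin{theorem}\label{th:main}
Fix $\varepsilon\in(0,1]$. Under Assumption~\ref{as:A1}, Algorithm~\ref{alg:A1} deterministically maintains a strict solution of \eqref{eq:system} for as long as the system is feasible, and it reports the first insertion that makes the system infeasible. Its total update time is $O(m^{1+\varepsilon})$, and each query takes $O(1)$ time in the worst case.
\end{theorem}

\subsection{Implementation remarks for Algorithm~\ref{alg:A1}}\label{subsec:remarks}
If $m$ is unknown, we start with the larger of $n$ and the constant in Assumption~\ref{as:A1}. Whenever this estimate is exceeded, we double it and insert all arcs again. The costs form a geometric series, so Theorem~\ref{th:main} remains valid.

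The numbers $Qp_v$ are integers of $O(\log m)$ bits, so queries take constant time on a word RAM. The algorithm is uniform in $\varepsilon$. Letting $\varepsilon$ decrease sufficiently slowly with $m$ gives total time $m^{1+o(1)}$ and query time $m^{o(1)}$. The constants grow rapidly with $1/\varepsilon$, and we make no claim of practical efficiency.

\section{Applications to topological ordering}\label{sec:app}
\begin{corollary}\label{co:order}
Fix $\varepsilon>0$. There is a deterministic algorithm that processes $m$ arc insertions into an initially empty directed graph on $n$ vertices in total time $O((m+n)^{1+\varepsilon})$, with the following property. After each insertion, it represents a total order of the vertices in which every strongly connected component is an interval and every arc between components points forward. In $O(1)$ worst-case time, it compares two vertices in this order and decides whether they belong to the same component.
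\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main} with $c=0$ and $W=1$. The system is always feasible, and an arc is tight exactly when it lies on a cycle. By Theorem~\ref{th:recover}, the classes are the strongly connected components. The function $p$ is constant on each of them and increases strictly along all other arcs. Order the vertices lexicographically by $(p_v,\rep(v),v)$.
\end{proof}

In particular, any $k$ given vertices can be listed in order in time $O(k\log k)$. For a satisfiable 2-CNF formula, one obtains a satisfying assignment by making a variable true exactly when it follows its negation in such an order of the implication graph \cite{APT}. Hence a satisfying assignment can be maintained under clause insertions within the same bounds.

\appendix
\section{Analysis of the data structure}

\subsection{Proof of Lemma~\ref{le:cover}: Maintaining a cover}\label{ap:cover}
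In this proof, $V$ denotes $V(G)$. Define $\vol(S):=\sum_{v\in S}(1+\deg v)$, with degrees taken in the initial graph. Then $|V|\leq2M$ and $\vol(V)\leq4M'\leq4M\leq2^{\lambda-1}$. A vertex that lies in $i$ clusters has \textit{mass} $\nu(v):=\mu^{i-1}$. Put $\theta:=1/(2\mu\omega\lambda)$.

We start with the single cluster $V$ of constant depth $R$, which satisfies (C1), (C2), and (C4). A separate copy of each induced graph $G[C]$ is stored in the data structure of Fact~\ref{fa:dist}. The family changes only by the splits described next.

\smallskip
\textit{Step 1: Splitting a cluster.}
Assume that $\nu(V)\leq4M$; Step 2 shows that this always holds. Suppose that we are given $s_1,s_2\in C$ at distance greater than $2\rho R$ in $G[C]$. Let $\Bc(s,\cdot)$ denote closed balls in $G[C]$. For $s\in\{s_1,s_2\}$, let $i\geq0$ be the least integer such that
\begin{equation}\label{eq:grow}
\nu\big(\Bc(s,2(i+1)R)\big)\leq(1+\theta)\,\nu\big(\Bc(s,2iR)\big).
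\end{equation}
Minimality gives $2^{i\theta}\leq(1+\theta)^i\leq4M$. Hence $i+1\leq\lambda/\theta$ and $2(i+1)R\leq\rho R$. The two outer balls are therefore disjoint.

Choose the center $s$ whose outer ball has the smaller volume, and write
\[
I:=\Bc(s,2iR),\qquad S:=\Bc(s,2(i+1)R).
\]
Then $\vol(S)\leq\vol(C)/2$. Dijkstra's algorithm finds an outer ball by scanning only the initial adjacency lists of its vertices. Running the two searches alternately, one unit of volume at a time, finds $S$ with $O(\lambda\vol(S))$ operations.

Let $\pi(v)$ be the distance from $s$ to $v$ in $G[C]$. We create the cluster $S$ and shrink $C$ to $C\setminus I$. On the former set $C$, their depths are
\[
d_S:=\min\big\{d_C,\,[2(i+1)R-\pi]_+\big\},\qquad d_{C\setminus I}:=\min\big\{d_C,\,[\pi-2iR]_+\big\},
\]
where $[\cdot]_+$ is the positive part. Both are zero elsewhere. Only values on $S$ have to be written.

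Both functions vanish outside their clusters. On an edge of $G[C]$, each is a minimum of two $1$-Lipschitz functions. On an edge $e$ from $v\in C$ to a vertex outside $C$, each has a value in $[0,d_C(v)]\subseteq[0,w_e]$ at $v$ and the value zero at the other end. Thus (C1) is preserved. If $d_C(v)=R$, then $d_S(v)=R$ when $\pi(v)\leq(2i+1)R$, and $d_{C\setminus I}(v)=R$ otherwise. Thus (C2) is preserved. Note also that exactly one of $s_1,s_2$ leaves $C$.

\smallskip
\textit{Step 2: Bound on the overlap.}
Give each vertex one token for every cluster that contains it. In a split, a vertex of $I$ moves a token from $C$ to $S$, and a vertex of $S\setminus I$ gains a token. A move at least halves the volume of the cluster holding the token, and clusters never grow. Hence each token moves at most $\lambda-1$ times.

We show by induction on the splits that $\nu(V)\leq2|V|$ and that each vertex has at most $\omega$ tokens. By \eqref{eq:grow}, a split increases $\nu(V)$ by at most $\mu\,\nu(S\setminus I)\leq\mu\theta\,\nu(I)$. Up to and including the current split, each vertex has been in a set $I$ at most $\omega\lambda$ times. Masses never decrease. Therefore, after this split,
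\[
\nu(V)\leq|V|+\mu\theta\omega\lambda\,\nu(V)=|V|+\tfrac12\nu(V).
\]
It follows that $\nu(V)\leq2|V|\leq4M\leq M^2\leq\mu^{\omega-1}$, which completes the induction.

This proves (C4), and shows that each vertex ever belongs to at most $\omega\lambda$ clusters. In particular, the volumes of all clusters at their creation sum to at most $4\omega\lambda M'$.

\smallskip
\textit{Step 3: Deciding when to split.}
Each cluster $C$ has a \textit{center}, initially any of its vertices. It also has a clock $T$, which counts the edges removed from $G[C]$ since its creation, whether by deletions or by splits.

At creation, every $v\in C$ receives a mark $(v,0)$. When the $\tau$-th edge is removed, each of its endpoints $v$ receives a mark $(v,\tau)$. The \textit{age} of this mark is $T-\tau$. A check of the mark is placed in a queue when the mark is created, and again whenever its age reaches one of $1,2,4,\dots$.

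After initialization and after every deletion, we perform queued checks until the queues of all clusters are empty. A check of $(v,\tau)$ does nothing if $v$ has left $C$. Otherwise, it asks for an estimate of the distance in $G[C]$ between $v$ and the center.
\begin{itemize}
\item If the estimate is at most $2\alpha\rho R$, then nothing changes.
\item Otherwise, the distance exceeds $2\rho R$, and we split $C$ using these two vertices. If the center leaves $C$, then $v$ becomes the center.
\end{itemize}
At the end of the check, either $v$ has left $C$, or it is within $2\alpha\rho R$ of the center in $G[C]$. A center is replaced only when it leaves the cluster.

\smallskip
\textit{Step 4: Bound on the diameter.}
Suppose that all queues are empty. Consider a mark $(v,\tau)$ of age $A$ with $v\in C$. At the end of its last check, $G[C]$ contained a path $P$ of length at most $2\alpha\rho R$ from $v$ to the center of that moment.

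If $P$ is still in $G[C]$, then its last vertex is still the center. This is always the case when $A=0$. Otherwise, $A\geq1$, and the last check took place when the clock exceeded $\tau+A/2$. Follow $P$ from $v$ up to its first missing edge, and let $v'$ be the vertex reached. Then $v'\in C$, and $v'$ is within $2\alpha\rho R$ of $v$. The missing edge was removed after the check, so it gave $v'$ a mark whose age is less than $A/2$.

Every vertex of $C$ has a mark, and all ages are at most $M$. Repeating the argument reaches the center after at most $\log_2M+2\leq\lambda-1$ paths. The diameter of $G[C]$ is therefore at most $4\alpha\rho(\lambda-1)R<\Lambda R$, which proves (C3).

\smallskip
\textit{Step 5: Total work.}
A cluster created with volume $U$ receives $O(U)$ marks, each of which is checked $O(\lambda)$ times. When the clock reaches $T$, the marks to be queued are those with $\tau=T$ or $\tau=T-2^i$, and we find them in lists indexed by $\tau$. The graph of the cluster undergoes $O(U)$ updates, and the split that created it costs $O(\lambda U)$. Summing over all clusters by Step 2 gives $M'\lambda^{O(1)}$ operations. \hfill$\square$

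\subsection{Proof of Lemma~\ref{le:reduce}: The reduced network}\label{ap:reduce}
By Lemma~\ref{le:static}, the current network has a $1$-compatible function $y^{*}$ with values in $[-MH,0]$. Put $z^{*}:=y^{*}-h$. Then $|z^{*}_v|\leq MH$ for all $v$. On a surviving old edge, both $(Dy^{*})_e$ and $(Dh)_e$ are within $w_e$ of $b_e$. Consequently,
\begin{equation}\label{eq:zstar}
|z^{*}_u-z^{*}_v|\leq2\,\dist_G(u,v)\qquad\text{for all }u,v\in V(G).
\end{equation}
For $C\in\Cc_j$ with $j<J$, let $z^{*}_C$ be the value of $z^{*}$ at any vertex of $C$. For the cluster of $\Cc_J$, let $z^{*}_C:=0$.

A spoke with $j<J$ satisfies $|z^{*}_a-z^{*}_C|\leq2R_{j+1}$ by \eqref{eq:zstar} and (C3). For $j=J$, the same inequality follows from $MH\leq R_J$. For a copy of a new edge,
\[
\big|(Dz^{*})_e-\big(b_e-(Dh)_e\big)\big|=|(Dy^{*})_e-b_e|\leq w_e.
\]
Hence $\Nc'$ is balanced.

The minimality of $J$ gives $2R_{J+1}\leq2\Lambda^2MH\leq2M^3H$, and the increments have absolute value at most $H+MH$. Finally, each new edge creates one copy and at most two terminals. By Lemma~\ref{le:cover}, a terminal belongs to at most $J\omega\lambda+1$ clusters during the phase, and it never returns to a cluster that it has left. This gives the bound on insertions. \hfill$\square$

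\subsection{Proof of Lemma~\ref{le:extend}: The extension formula}\label{ap:extend}
If there is no terminal, then all edges are old and $h$ is $1$-compatible. Assume therefore that a terminal exists. Compatibility on the spokes says that
\begin{equation}\label{eq:spoke}
z_a\leq z_C+2K'R_{j+1}\leq z_a+4K'R_{j+1}\qquad\text{for every terminal }a\in C\in\Cc_j.
\end{equation}
We must show that the error on each edge $e$ is at most $2\beta w_e$.

\smallskip
\textit{Step 1: New edges.}
Let $a$ be a terminal. By \eqref{eq:spoke}, every term in \eqref{eq:extend} for $v=a$ is at least $z_a$. By (C2), some $C\in\Cc_0$ has $d_C(a)=R_0$, and its term is at most $z_a+4K'\Lambda$. Thus $0\leq\hat{z}_a-z_a\leq4K'\Lambda$. Both endpoints of a new edge $e$ are terminals, and $w_e\geq1$. Therefore
\[
|(D(h+\hat{z}))_e-b_e|\leq K'w_e+4K'\Lambda\leq2\beta w_e.
\]

\textit{Step 2: An upper bound from any terminal.}
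We claim that
\begin{equation}\label{eq:upper}
\hat{z}_v\leq z_a+4K'\Lambda^2\,\dist_G(v,a)\qquad\text{for every terminal }a\text{ and every }v\in V(G)\setminus\{a\}.
\end{equation}
Let $i$ be the least index in $\{1,\dots,J\}$ with $\dist_G(v,a)<R_i$, and let $i:=J$ if there is none. Since $\dist_G(v,a)\geq1=R_0$, in both cases $\dist_G(v,a)\geq R_{i-1}$.

Choose $C\in\Cc_i$ with $d_C(v)=R_i$. If $i=J$, then $C$ contains $a$. If $i<J$, then (C1) gives $d_C(a)\geq R_i-\dist_G(v,a)>0$, so again $a\in C$. Hence $C$ is active, and \eqref{eq:spoke} yields $\hat{z}_v\leq z_a+4K'R_{i+1}$. As $R_{i+1}=\Lambda^2R_{i-1}$, this proves \eqref{eq:upper}.

\smallskip
\textit{Step 3: Old edges.}
Let $e$ be a surviving old edge with endpoints $u$ and $v$, in either order. Let $C\in\Cc_j$ attain the minimum that defines $\hat{z}_u$. If $v\in C$, then (C1) gives $\hat{z}_v\leq\hat{z}_u+\beta w_e$.

Suppose that $v\notin C$. Then $j<J$, and (C1) gives $d_C(u)\leq w_e$. Let $a$ be a terminal in $C$. By \eqref{eq:spoke},
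\[
\hat{z}_u\geq z_a+\beta(R_j-w_e).
\]
By (C3), $\dist_G(v,a)\leq w_e+R_{j+1}$. Since $v\neq a$ and $4K'\Lambda^2R_{j+1}=\beta R_j$, inequality \eqref{eq:upper} gives
\[
\hat{z}_v\leq z_a+\beta R_j+4K'\Lambda^2w_e.
\]
In both cases, $\hat{z}_v-\hat{z}_u\leq(\beta+4K'\Lambda^2)w_e$. Exchanging $u$ and $v$, and adding the error of $h$, we obtain
\[
|(D(h+\hat{z}))_e-b_e|\leq(1+\beta+4K'\Lambda^2)w_e\leq2\beta w_e.
\]
This completes the proof. \hfill$\square$

\subsection{Proof of Theorem~\ref{th:oracle}: The recursion}\label{ap:oracle}
\textit{Step 1: Parameters.}
For $0\leq i\leq r$, let $H_i:=(2M^3)^iH$. Since $H_r\leq M^{O(1)}$ and $\Lambda\geq M^{1/r^2}$, the number $J$ of Subsection~\ref{subsec:reduce} is at most a constant $\bar{J}$ for all these bounds. Put
\[
\gamma:=2\bar{J}\omega\lambda+3,\qquad k:=\lceil M^{1/r}\rceil,\qquad M_i:=M(\gamma/k)^i,\qquad K_i:=(8\Lambda^3)^{r-i}.
\]
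Here $\gamma=O(\log M)$. For large $M$, we have $1\leq M_i\leq M$ and $M_r\leq\gamma^r$.

\smallskip
\textit{Step 2: Construction.}
An \textit{instance of level $i$} handles an initially empty network that receives at most $M_i$ insertions and is balanced and $H_i$-bounded after every batch. It represents a $K_i$-compatible function. An instance of level $r$ applies Lemma~\ref{le:static} after every batch.

An instance of level $i<r$ works in phases, the first of which starts with the empty network. Each phase has its own instance of level $i+1$, which holds the reduced network. When a batch arrives, we count the insertions of the current phase, including that batch.
\begin{itemize}
\item If the count exceeds $M_i/k$, then we discard the structures of the phase and start a new phase from the network as it is after the batch.
\item Otherwise, we delete the appropriate old edges from the covers and record the new terminals. We then pass the net change of the reduced network, if there is any, to level $i+1$ as one batch.
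\end{itemize}
Thus Lemma~\ref{le:static} is applied only to balanced networks. By Lemma~\ref{le:reduce}, the next instance receives at most $\gamma M_i/k=M_{i+1}$ insertions, and its network is balanced and $H_{i+1}$-bounded after every batch.

The function represented at level $i$ is $h+\hat{z}$, where $z$ is represented at level $i+1$ and $K'=K_{i+1}$. Downward induction with Lemma~\ref{le:extend} shows that it is $K_i$-compatible. We take $K:=K_0=M^{3/r+o(1)}$.

\smallskip
\textit{Step 3: Update time.}
Each completed phase accounts for more than $M_i/k$ insertions. An instance therefore has at most $k$ phases, and there are at most $k^i$ instances of level $i$.

Apart from the next level, a phase needs one application of Lemma~\ref{le:static} and $M_i\lambda^{O(1)}$ further operations. Indeed, a spoke changes only when a vertex becomes a terminal or when a cover explicitly changes a membership. Since $k^{i+1}M_i=k\gamma^iM$, all levels $i<r$ together perform $M^{1+1/r}\lambda^{O(1)}\leq M^2$ such operations.

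One copy of the data structure of Fact~\ref{fa:dist}, of this size, can hold the disjoint union of all graphs $G[C]$ ever created. The levels $i<r$ thus take time $M^{1+1/r+o(1)}$, including the static computations. An instance of level $r$ receives at most $2M_r$ batches, so that level takes time $k^rM_r^2M^{o(1)}\leq\gamma^{2r}M^{1+o(1)}$.

\smallskip
\textit{Step 4: Query time.}
At each level, a vertex stores its value of $h$ and pointers to its clusters, together with its depths. A cluster stores its number of terminals and a pointer to its vertex at the next level. A vertex with no record in the current phase is isolated and has value zero.

Evaluating \eqref{eq:extend} takes at most $\bar{J}\omega+1$ queries to the next level. A query at level zero therefore takes $O((\bar{J}\omega+1)^r)=O(1)$ operations. All numbers involved are integers of absolute value $M^{O(1)}$. \hfill$\square$

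\section{Correctness and iteration-complexity analysis of Algorithm~\ref{alg:A1}}
We begin with the progress made by one step.

\begin{lemma}\label{le:step}
Every outcome $\mathrm{(i)}$ of \textsc{Step} keeps $x$ positive and decreases $\Psi$ by at least $5\zeta^2$.
\end{lemma}

\begin{proof}
Before the step, $|x_e-\bar{x}_e|\leq\zeta/\ell_e$. Also, $|\Delta_e|\leq\zeta/\ell_e$ and $1/\ell_e\leq\bar{x}_e$. Hence every point $x'$ of the segment from $x$ to $x+\Delta$ satisfies $|x'_e-\bar{x}_e|\leq2\zeta\bar{x}_e$. Since $\zeta\leq1/80$, it is positive, and
\[
1-5\zeta\leq(1+2\zeta)^{-2}\leq\frac{\varphi'(x'_e)}{\varphi'(\bar{x}_e)}\leq(1-2\zeta)^{-2}\leq1+5\zeta.
\]
Thus $\norms{\nabla\Psi(x')-g}_{\ell}^{*}\leq5\zeta$ along the segment. Integration gives
\[
\Psi(x+\Delta)-\Psi(x)\leq\iprods{g,\Delta}+5\zeta\norms{\Delta}_{\ell}\leq-5\zeta^2.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{le:dualize}: Inexact solution of the subproblem}\label{ap:dualize}
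We have $\eta Q=2m^7$ and $\ell_e\geq1/\bar{x}_e$. Hence $\eta Q\ell_e\geq1$, and
\[
\eta Q\ell_e+1\leq w_e\leq3\eta Q\ell_e.
\]
By \eqref{eq:subprob}, some $y^{*}$ satisfies $|(Dy^{*})_e+g_e|\leq\eta\ell_e$ for all $e$. Then $|Q(Dy^{*})_e-b_e|\leq\eta Q\ell_e+1\leq w_e$, so $\Nc$ is balanced.

If $\tilde{y}$ is $K$-compatible, then
\[
|(D\tilde{y})_e+Qg_e|\leq Kw_e+1\leq4K\eta Q\ell_e=Q\ell_e/2.
\]
Dividing by $Q$ and substituting $g_e=c_e+\sigma-\ell_e$ gives \eqref{eq:slack}. \hfill$\square$

\subsection{Proof of Theorem~\ref{th:dual}: The dual scheme}\label{ap:dual}
\textit{Step 1: Upper bound on $\Psi$.}
Initially $\Psi=0$. An insertion adds $(c_e+\sigma)\delta+\varphi(\delta)\leq2+\ln(mW)$. By Lemma~\ref{le:step}, after $t$ steps,
\begin{equation}\label{eq:psi_upper}
\Psi(x)\leq m\big(2+\ln(mW)\big)-5\zeta^2t.
\end{equation}

\textit{Step 2: Lower bound on $\Psi$.}
Suppose that there is no negative cycle. We have $x>0$ and $D^{\top}x=\delta D^{\top}\one$. Hence $x$ decomposes into flows on cycles and on simple directed paths, where the paths have total value at most $m\delta\leq1$.

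Each path has weight at least $-mW$, so the paths contribute at least $-m$ to $\iprods{c,x}$. Let $P$ be the total value on cycles of positive weight. These weights are at least one, so $\iprods{c,x}\geq P-m$. Moreover, $\frac{\sigma}{2}x_e-\ln x_e\geq-\ln(2/\sigma)$. Therefore
\[
\Psi(x)\geq P-m-m\ln(2/\sigma)+\sum_{e}\Big(\frac{\sigma x_e}{2}+\frac{\delta}{x_e}\Big).
\]
Together with \eqref{eq:psi_upper}, this yields
\[
5\zeta^2t+P+\sum_{e}\Big(\frac{\sigma x_e}{2}+\frac{\delta}{x_e}\Big)\leq B\leq m^2-1.
\]
All terms on the left are nonnegative, so (a) and (b) follow. In particular, the algorithm does not halt. An arc that is not tight is used only by paths and by cycles of positive weight. Its flow is at most $P+1\leq m^2$, which proves (c).

\smallskip
\textit{Step 3: Negative cycles.}
Let $Z$ be a negative cycle, and let $\Delta$ be its indicator vector. Then
\[
\iprods{g,\Delta}=\sum_{e\in Z}(c_e+\sigma)-\norms{\Delta}_{\ell}\leq-1+m\sigma-\norms{\Delta}_{\ell}<-\eta\norms{\Delta}_{\ell}.
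\]
Outcome (ii) is therefore impossible. Stage 2 continues until the algorithm halts, at the latest when $t$ exceeds $t_{\max}$. \hfill$\square$

\subsection{Proof of Theorem~\ref{th:recover}: An exact primal solution}\label{ap:recover}
When Stage 3 is reached, there is no negative cycle by Theorem~\ref{th:dual}, and the hypotheses of Lemma~\ref{le:dualize} hold. Hence $\Nc$ is balanced after every batch. The size bounds required by Theorem~\ref{th:oracle} are verified in Appendix~\ref{ap:main}, independently of the present proof. Thus $y:=\tilde{y}/Q$ satisfies
\[
s_e:=c_e+\sigma+(Dy)_e\geq\ell_e/2>0\qquad\text{for all }e\in E.
\]

\textit{Step 1: Recognizing tight arcs.}
An arc that is not tight now was not tight earlier. Since $\bar{x}_e$ is an earlier value of $x_e$, Theorem~\ref{th:dual}(c) gives $\ell_e\geq1/\bar{x}_e\geq m^{-2}$ for such an arc.

If $e$ lies on a cycle $Z$ of weight zero, then the positive numbers $s_{e'}$, $e'\in Z$, sum to $|Z|\sigma\leq m^{-4}$. Hence
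\begin{equation}\label{eq:tight}
\ell_e\leq2m^{-4}<m^{-2}\qquad\text{and}\qquad|c_e+(Dy)_e|\leq m^{-4}.
\end{equation}
This proves the criterion. Since it also held after the previous insertion, an arc that has just become tight is new or has a changed value of $\ell_e$. It therefore belongs to $E'$. By induction, the classes are the connected components formed by the tight arcs.

\smallskip
\textit{Step 2: Equality on tight arcs.}
Let $p^{*}$ be any solution of \eqref{eq:system}. The arcs used for merging form a spanning tree of each class, and $(Do)_e=-c_e=(Dp^{*})_e$ on these arcs. Hence $o-p^{*}$ is constant on each class, and so is $p-p^{*}$. It follows that $c_e+(Dp)_e=0$ for every tight arc.

\smallskip
\textit{Step 3: Strict inequality on the other arcs.}
The function $y-p$ vanishes at every representative. By Step 2 and \eqref{eq:tight}, it changes by at most $m^{-4}$ across a tight arc. Therefore $|y_v-p_v|\leq m^{-3}$ for all $v$. For an arc that is not tight, we obtain
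\[
c_e+(Dp)_e\geq s_e-\sigma-2m^{-3}\geq\tfrac12m^{-2}-m^{-5}-2m^{-3}>0,
\]
since $m\geq5$. \hfill$\square$

\subsection{Proof of Theorem~\ref{th:main}: Total running time}\label{ap:main}
Since $M\leq m^2$, we have $K\leq m^{6/r+o(1)}$. By \eqref{eq:params},
\[
t_{\max}=O\big(K^2\kappa^{-2}m\log m\big)\leq m^{1+12/r+o(1)}.
\]
The algorithm calls \textsc{Step} at most $t_{\max}+m+1$ times, which is at most $N$ for large $m$. The halting test keeps every $\bar{x}_e$ used in \eqref{eq:metric} within $[\delta m^{-2},2m^7]$. Hence all lengths, inverse lengths, gradients, and increments are polynomially bounded. By Fact~\ref{fa:cycle}, Stages 1 and 2 take total time $N^{1+o(1)}$ and report at most $N^{1+o(1)}$ arcs.

The network $\Nc$ therefore receives at most $m+N^{1+o(1)}\leq M$ insertions, and it is balanced after every batch by Lemma~\ref{le:dualize}. By Theorem~\ref{th:oracle}, its updates take time
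\[
M^{1+1/r+o(1)}\leq m^{1+16/r+o(1)}=O(m^{1+\varepsilon}).
\]
A vertex changes its representative only when the size of its class at least doubles, so all merges take time $O(n\log n)$. A query reads $\rep(v)$ and $o_v$ and evaluates one value of $\tilde{y}$, which takes constant time. Correctness follows from Theorems~\ref{th:dual} and~\ref{th:recover}. \hfill$\square$

\end{document}
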